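\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\dbD{{\mathbb D}}\def\dbE{{\mathbb E}}\def\dbF{{\mathbb F}}
\def\dbH{{\mathbb H}}\def\dbI{{\mathbb I}}\def\dbP{{\mathbb P}}
\def\dbR{{\mathbb R}}\def\dbT{{\mathbb T}}\def\dbZ{{\mathbb Z}}
\def\calA{{\mathcal A}}\def\calH{{\mathcal H}}\def\calL{{\mathcal L}}
\def\calP{{\mathcal P}}\def\calT{{\mathcal T}}\def\calX{{\mathcal X}}
\def\calZ{{\mathcal Z}}
\def\grE{{\mathfrak E}}\def\grJ{{\mathfrak J}}\def\grL{{\mathfrak L}}
\def\grM{{\mathfrak M}}\def\grN{{\mathfrak N}}\def\grS{{\mathfrak S}}
\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}
\def\d{{\,{\rm d}}}
\DeclareMathOperator{\mes}{mes}

\begin{document}
\title[Vinogradov's mean value theorem]{Vinogradov's mean value theorem\\ at the critical exponent}
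\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that when $k\ge 3$ and $s=\frac12k(k+1)$, Vinogradov's integral is $O(X^s(\log X\log\log X)^{1/2})$. The order of growth $X^s\log X$ found in the quadratic case therefore occurs in no higher degree. We also evaluate asymptotically the contribution from the points at which the Weyl sum exceeds $X^{1/2}\exp(C\sqrt{\log X\log\log X})$.
\end{abstract}
\maketitle

\section{Introduction}
Vinogradov's mean value is now known in every degree to within a factor $X^\eps$. The true size of this factor is hardest to determine at the critical exponent, where the diagonal solutions and the major arcs contribute equally. In the quadratic case, each dyadic range of values of the Weyl sum between $X^{1/2}$ and $X$ contributes a like amount, and a logarithm results. Our purpose is to prove that higher degrees behave differently.

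When $\alpha\in\dbR^k$, put $e(z)=e^{2\pi iz}$ and
$$f_k(\alpha;X)=\sum_{1\le x\le X}e(\alpha_1x+\ldots+\alpha_kx^k),\qquad J_{s,k}(X)=\int_{[0,1)^k}|f_k(\alpha;X)|^{2s}\d\alpha .$$
For integral $s$, this is the number of solutions of the system
$$x_1^j+\ldots+x_s^j=y_1^j+\ldots+y_s^j\quad(1\le j\le k)$$
in positive integers not exceeding $X$. We write $K=\frac12k(k+1)$ throughout. By means of efficient congruencing, Wooley \cite[Theorem 1.1]{Woo2012} proved that
\begin{equation}\label{1.1}
J_{s,k}(X)\ll X^\eps(X^s+X^{2s-K})
\end{equation}
whenever $s\ge 2K$. The restriction on $s$ was removed by Wooley \cite{Woo2016} for $k=3$, and by Bourgain, Demeter and Guth \cite{BDG} for $k\ge4$ (see also \cite{GLYZ,Woo2019}). When $k\ge3$ it is conjectured that the factor $X^\eps$ may be omitted (see \cite[equation (7.5)]{Vau}), and for $s>K$ the circle method confirms this. Our main result, established in \S9, concerns the exponent $s=K$.

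\begin{theorem}\label{theorem1.1}
Suppose that $k\ge 3$. Then for large $X$ one has
$$J_{K,k}(X)\ll X^K(\log X\log\log X)^{1/2}.$$
\end{theorem}

By H\"older's inequality and a trivial estimate, the same factor may replace $X^\eps$ in (\ref{1.1}) for every $s$. The hypothesis $k\ge3$ is necessary, since $J_{3,2}(X)\sim 18\pi^{-2}X^3\log X$ (see Blomer and Br\"udern \cite{BB}).

Explicit substitutes for $X^\eps$ at the critical exponent have been obtained by Schippa \cite{Sch} for $k=3$, and by Johnsrude and Lin \cite{JL} for general $k$. These grow faster than any power of $\log X$. Much more is known for the parabola, where Guth, Maldague and Wang \cite{GMW} reduced the loss in decoupling to a power of the logarithm. Recently Deng, Fan, Guo, Guo and Luo \cite{DFGGL} removed the loss from the subcritical moments of quadratic sums with arbitrary coefficients, and Du \cite{Du} has treated the sharp logarithmic loss in decoupling. In another direction, Jeong and Oh \cite{JO} have localised (\ref{1.1}) to short intervals in $\alpha_k$. No argument that applies equally to $k=2$ can give $J_{K,k}(X)=o(X^K\log X)$, and the proof of Theorem \ref{theorem1.1} makes essential use of the arithmetic of the unweighted sum.

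We do not reach the conjectured bound $J_{K,k}(X)\ll X^K$. We do show that any failure of it must come from values of $f_k(\alpha;X)$ barely larger than $X^{1/2}$. Define
$$\grS_k(\sigma)=\sum_{q=1}^\infty\sum_{\substack{1\le a_1,\ldots,a_k\le q\\(q,a_1,\ldots,a_k)=1}}\Bigl|q^{-1}\sum_{x=1}^qe((a_1x+\ldots+a_kx^k)/q)\Bigr|^\sigma$$
and
$$\grJ_k(\sigma)=\int_{\dbR^k}\Bigl|\int_0^1e(\beta_1x+\ldots+\beta_kx^k)\d x\Bigr|^\sigma\d\beta .$$

\begin{theorem}\label{theorem1.2}
Suppose that $k\ge3$, and that $C$ is sufficiently large in terms of $k$. Let $\grL$ be the set of $\alpha\in[0,1)^k$ for which
$$|f_k(\alpha;X)|\ge X^{1/2}\exp\bigl(C(\log X\log\log X)^{1/2}\bigr).$$
Then
$$\int_\grL|f_k(\alpha;X)|^{2K}\d\alpha\sim\grS_k(2K)\grJ_k(2K)X^K.$$
\end{theorem}

Several ideas in the proofs have antecedents. The descent through powers of a prime belongs to the method of Linnik \cite{Lin} and Wooley \cite{Woo2012}, and the subgroups of \S4 are analogues of the boxes used in decoupling \cite{BDG,GLYZ}. We halt the descent with a variance estimate of the kind familiar from the high-low method \cite{GMW}. Entropy has been applied to decoupling for the paraboloid in \cite{Ent}, and Lemma \ref{lemma3.2} is a form of Johnson's bound \cite{Joh}. The plan of assembling a global frequency from local ones that are linked by many primes comes from work on Fourier uniformity by Matom\"aki, Radziwi\l\l\ and Tao \cite{MRT} and by Walsh \cite{Wal}.

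We outline the argument in \S2 and fix notation in \S3. In \S4 we prove the basic entropy inequality, and in \S5 we deduce that large values are well spaced. This allows us in \S6 to compare sums of different lengths without loss. The gain over the quadratic case comes from the combinatorial argument of \S7 together with the estimate of \S8, and we combine these in \S9.

\section{A sketch of the argument}
Fix a small number $\mu$, and call $\alpha$ a \emph{peak} of length $X$ when $|f_k(\alpha;X)|>\mu X$. Put $\lambda=\mu X^{1/2}$. If the peaks have measure $M\lambda^{-2K}$, then those of size about $\mu X$ contribute about $MX^K$ to $J_{K,k}(X)$. We first show that $M\ll1$, and our real task is to prove that $M$ is small.

Suppose that it is not, and let $Q$ be a small power of $\lambda$. A sum of length $X$ splits, modulo a prime $q$ close to $Q$, into $q$ Weyl sums of length $Y\approx X/Q$. Thus a peak of length $X$ yields a \emph{line} of peaks of length $Y$. Different lines hardly overlap, and so they account for a substantial proportion of all the peaks of length $Y$. This holds for every $q$, although the set of shorter peaks does not depend on $q$. Many of the shorter peaks therefore lie on lines belonging to many different primes.

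We amalgamate the lines belonging to $\ell$ primes with product $W$. The outcome is a large supply of polynomials whose sums of length $WY$ have peaks in many residue classes modulo $W$. When $W$ is a high power of $Y$, such polynomials have nearly rational coefficients and can be counted. If $k\ge3$, there are too few of them.

We need $\ell\asymp\log Y/\log Q$ primes. Each costs a power of $\log Y$ in density, and we can afford a total loss of a small power of $Q$. These requirements are compatible when $(\log Q)^2$ exceeds a large multiple of $\log Y\log\log Y$, and this accounts for the shape of our theorems.

\section{Notation and preliminary lemmata}
Henceforth $k\ge3$ is fixed. Implicit constants may depend on $k$, and on $s$, $m$, $\sigma$ and $\eps$ when these appear. Statements involving $\eps$ are asserted for every $\eps>0$. We put $\dbT=\dbR/\dbZ$, and identify $\alpha\in\dbT^k$ with the polynomial $\alpha(x)=\alpha_1x+\ldots+\alpha_kx^k$, constant terms always being discarded. It suffices to consider integral $X$, and we work with
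$$f(\alpha;X)=\sum_{0\le x<X}e(\alpha(x)),$$
the modulus of which has the same distribution as that of $f_k(\alpha;X)$.

Write $\Gamma(n)=(n^{-1}\dbZ/\dbZ)^k$, and let $A_{q,t}\alpha$ be the polynomial $\alpha(qx+t)$. The endomorphism $A_{q,t}$ of $\dbT^k$ preserves Haar measure. Its kernel has order $q^K$, depends on $t$ only modulo $q$, and lies between $\Gamma(q)$ and $\Gamma(q^k)$. Moreover $A_{q,t}A_{r,u}=A_{qr,u+rt}$, and
\begin{equation}\label{3.1}
f(\alpha;qY)=\sum_{0\le t<q}e(\alpha(t))f(A_{q,t}\alpha;Y).
\end{equation}

\begin{lemma}\label{lemma3.1}
Let $p>k$ be prime. If $\gamma\in\ker A_{p,t}$ for $k$ distinct residues $t$ modulo $p$, then $\gamma\in\Gamma(p)$.
\end{lemma}

\begin{proof}
Otherwise $\gamma=R(x)/p^n$, where $n\ge2$ and the integral polynomial $R$ is non-constant modulo $p$. The linear coefficient of $A_{p,t}\gamma$ is $R'(t)/p^{n-1}$. Hence $R'$ has $k$ roots modulo $p$, which is impossible.
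\end{proof}

\begin{lemma}\label{lemma3.2}
Let $B_1,\ldots,B_n$ be subsets of a set with at most $v$ elements. Suppose that $|B_i|^2\ge2kv$ for each $i$, and that $|B_i\cap B_j|<k$ for $i\ne j$. Then $\sum_i|B_i|\le2v$.
\end{lemma}

\begin{proof}
If $\Sigma$ denotes the sum, then Cauchy's inequality gives $\Sigma^2\le v(\Sigma+kn^2)\le v\Sigma+\frac12\Sigma^2$.
\end{proof}

In \S\S4 and 5 we write $\lg$ for the logarithm to a base specified there. We use $\dbH$ and $\dbI$ for entropy and mutual information to that base, and assume their standard properties (see \cite[Chapter 2]{CT}). Random points $\alpha$ of $\dbT^k$ will always have bounded density. We denote by $\dbD(\alpha)$ the relative entropy of $\alpha$ with respect to Haar probability measure, with similar notation on quotients of $\dbT^k$ and for conditional versions. When $G\subseteq G'$ are finite subgroups, one has
\begin{equation}\label{3.2}
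\dbD(\alpha+G)-\dbD(\alpha+G')=\lg[G':G]-\dbH(\alpha+G\mid\alpha+G').
\end{equation}
Jensen's inequality shows that for $\phi\ge0$ one has
\begin{equation}\label{3.3}
\dbD(\alpha)\ge\dbE\lg\phi(\alpha)-\lg\int\phi .
\end{equation}
Likewise, if $Z$ takes values in a set of $n$ elements on which $\phi$ has mean at most $B$, then
\begin{equation}\label{3.4}
\lg n-\dbH(Z)\ge\dbE\lg\phi(Z)-\lg B.
\end{equation}

\section{The descent through residue classes}
Let $p>k$ be a prime, take $p$ as the base of $\lg$, and suppose that $p^N\le X$. For a residue $t$ modulo $p^N$, let $t_a$ be its least non-negative residue modulo $p^a$. Let $f_a=f_a(\alpha;t)$ be the part of $f(\alpha;X)$ with $x\equiv t\pmod{p^a}$. When $0\le a<N$, put
$$\Sigma_a=\sum_{j=0}^{p-1}|f_{a+1}(\alpha;t_a+jp^a)|^2,\qquad u_a=|f_a|^2/\Sigma_a,\qquad\pi_a=|f_{a+1}|^2/\Sigma_a,$$
with $u_a=0$ if $\Sigma_a=0$. Thus $0\le u_a\le p$.

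Given a random point $\alpha$ with $|f(\alpha;X)|\ge1$, we choose the digits of $t$ in turn, passing from $t_a$ to $t_{a+1}$ with probability $\pi_a$. We then allow the pair $(\alpha,t)$ to be conditioned on an event $\calA$. With respect to the resulting distribution, define
$$\psi_a=\dbE\lg u_a,\qquad\Lambda_a=\dbE\lg(p^a|f_a|^2/X),$$
$$z_a=1-\dbH(t_{a+1}\mid\alpha,t_a),\qquad\zeta_n=z_0+\ldots+z_{n-1}.$$
We have $u_a=\pi_a|f_a|^2/|f_{a+1}|^2$, and the conditioned distribution has relative entropy $\lg(1/\dbP(\calA))$ with respect to the original one. Hence
\begin{equation}\label{4.1}
\sum_{a<n}\psi_a=\Lambda_0-\Lambda_n+\zeta_n+O(\lg(1/\dbP(\calA)))\quad(0\le n\le N).
\end{equation}
Put $\eta=1/(4K)$, and call $a$ \emph{active} when $u_a\ge p^\eta$ almost surely. Let $\gamma_a=1$ when $a$ is active, and $\gamma_a=\max\{\psi_a,0\}$ otherwise. For $a\ge N$ we put $\psi_a=\gamma_a=0$. Finally, write
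$$g_a=\sum_{r=1}^{k-1}(k-r)\gamma_{a+r-1}.$$

The polynomials $\sum_{j=1}^kb_jp^{-e_j}(x-t)^j$ with $b_j\in\dbZ$ form a subgroup of $\dbT^k$ of order $p^{e_1+\ldots+e_k}$, which we call the group with exponents $e_j$. It depends only on $t_c$ provided that $e_{j+1}-e_j\le c$ for all $j$. When $0\le c\le a$, let $G(a,c)$ be the group with exponents $a+(j-1)c$, and put
$$h(a,c)=\dbD(\alpha+G(a,c)\mid t_c),\qquad h_c=h(c,c).$$
Since $G(c,c)=\ker A_{p^c,t}$, we have $h_c=\dbD(A_{p^c,t_c}\alpha\mid t_c)$. The dependence between $\alpha$ and $t$ is measured by
$$\Theta(a,c)=N-c-\dbH(t\mid t_c,\alpha+G(a,c)).$$
This lies in $[0,\zeta_N]$ and is non-increasing in each variable. The numbers $\Delta(a,c)=\Theta(a,c)-\Theta(a+1,c+1)$ are therefore non-negative, and
\begin{equation}\label{4.2}
\sum_{0\le c<N}\Delta(c+r,c)\le\zeta_N\quad(r\ge0).
\end{equation}

\begin{lemma}\label{lemma4.1}
Suppose that $0\le c<a<N$ and $1\le r<k$, and write $Z=\alpha+G(a,c)$. Let $G_r$ be obtained from $G(a,c)$ by adding $1$ to the exponents with $j>r$. Then
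\begin{align}
h(a,c)-h(a+1,c)&\ge k(\psi_a-\Delta(a,c))-O(1/\log p),\label{4.3}\\
k-r-\dbH(Z\mid t_{c+1},\alpha+G_r)&\ge(k-r)(\psi_a-\Delta(a,c))-O(1/\log p).\label{4.4}
\end{align}
If $a$ is active, then also
\begin{equation}\label{4.5}
\dbH(Z\mid t_{c+1},\alpha+G_r)\ll\Delta(a,c)+1/\log p.
\end{equation}
\end{lemma}

\begin{proof}
Condition on $W=(t_c,\alpha+G(a+1,c))$, and write $t_{c+1}=t_c+p^c\theta$. In the variable $y=(x-t_c)/p^c$, the elements of $G(a+1,c)$ take the form $R(y)p^{c-a-1}$ with $R$ integral. On choosing an origin and passing to $R'$ modulo $p$, we may regard $Z$ as a polynomial over $\dbF_p$ of degree less than $k$. To specify $t_{c+1}$ and $\alpha+G_r$ is then to specify $\theta$ and the residue of $Z$ modulo $(y-\theta)^r$.

Since $a>c$, the addition of $R(y)p^{c-a-1}$ to $\alpha$ multiplies $f_{a+1}(\alpha;t_a+jp^a)$ by $e(jR'(\theta)/p)$, apart from a unimodular factor independent of $j$. So for fixed $t$, the quantity $u_a=u_a(Z,t)$ is a function of $Z(\theta)$, with mean at most $1$. Put $\rho(t)=p^{-1}\dbP(t\mid W,\theta)$, choosing the conditional distribution arbitrarily when $\theta$ has probability zero. Then
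$$\Upsilon(Z)=\sum_t\rho(t)u_a(Z,t)=p^{-1}\sum_{\xi\in\dbF_p}\nu_\xi(Z(\xi)),$$
where each function $\nu_\xi:\dbF_p\to[0,p]$ has mean at most $1$. Also
\begin{equation}\label{4.6}
\dbE\lg\frac{\dbP(t\mid W,Z)}{\rho(t)}=1+\dbH(t\mid W,\theta)-\dbH(t\mid W,Z)\le\Delta(a,c),
\end{equation}
and so Jensen's inequality yields $\dbE\lg\Upsilon(Z)\ge\psi_a-\Delta(a,c)$.

If $Z$ is uniformly distributed in a residue class modulo $(y-\theta)^r$, then its values at any $k-r$ distinct points other than $\theta$ are uniform and independent. The term $\xi=\theta$ contributes at most $1$ to $\Upsilon$. On expanding, and using the bound $\nu_\xi\le p$ for repeated indices, we find that $\Upsilon^{k-r}$ has mean $O(1)$ on this class. Similarly, the mean of $\Upsilon^k$ over all $Z$ is $O(1)$. Now (\ref{4.3}) and (\ref{4.4}) follow from (\ref{3.2}) and (\ref{3.4}).

In proving (\ref{4.5}) we may suppose that $p$ is large. There are at most $p^{2-3\eta/4}$ pairs $(\xi,v)$ with $\nu_\xi(v)\ge p^{3\eta/4}$. Let $\calZ$ be the set of polynomials whose graphs contain at least $p^{1-\eta/4}$ of these pairs. By Lemma \ref{lemma3.2} we have $|\calZ|\le2p^{1-\eta/2}$. Call $(Z,t)$ \emph{exceptional} unless $Z$ belongs to $\calZ$ and no other member of $\calZ$ agrees with it at $\theta$.

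For each $Z$, the set of exceptional $t$ with $u_a(Z,t)\ge p^\eta$ has $\rho$-measure $O(p^{-\eta/4})$. Indeed, when $Z\in\calZ$, at most $k|\calZ|$ values of $\theta$ are involved. When $Z\notin\calZ$, we discard the $\theta$ with $\nu_\theta(Z(\theta))\ge p^{3\eta/4}$, and apply Markov's inequality for the others. Since $a$ is active, it follows from (\ref{4.6}) and the data processing inequality that
$$\dbP((Z,t)\text{ is exceptional})\ll\Delta(a,c)+1/\log p.$$
Outside this event $Z$ is determined by $W$, $\theta$ and $Z(\theta)$, and this gives (\ref{4.5}).
\end{proof}

We next add these inequalities along a path from $(0,0)$ to $(n,n)$.

\begin{lemma}\label{lemma4.2}
When $1\le n\le N$, one has
\begin{equation}\label{4.7}
h_0-h_n\ge\sum_{r=0}^{k-1}(k-r)\sum_{c<n}\psi_{c+r}-(K-k+1)\zeta_N-O(N/\log p).
\end{equation}
Moreover, if $a(c)\in\{c+1,c+2\}$ for $0\le c<n$, and $a(n-1)=n$, then
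\begin{equation}\label{4.8}
h_0-h_n\ge k\sum_{a<n}\psi_a+\sum_{c<n}g_{a(c)}-O(\zeta_N+N/\log p).
\end{equation}
\end{lemma}

\begin{proof}
By orthogonality and Newton's identities over $\dbF_p$, the mean of $u_c^k$ on any coset of $G(c+1,c)$ is at most $k!$. Hence
\begin{equation}\label{4.9}
h(c,c)-h(c+1,c)\ge k\psi_c-O(1/\log p).
\end{equation}

Now let $a>c$, and let $G^{(r)}$ have exponents $a+(j-1)c+\min\{j-1,r\}$. Then $G^{(0)}=G(a,c)$ and $G^{(k-1)}=G(a,c+1)$, and $G^{(r-1)}$ has index $p^{k-r}$ in $G^{(r)}$. Put $a'=a+r-1$, and form $G_r$ as in Lemma \ref{lemma4.1} with $a'$ in place of $a$. Since $G^{(r-1)}=G^{(r)}\cap G(a',c)$ and $G^{(r)}\subseteq G_r$, we have
$$\dbH(\alpha+G^{(r-1)}\mid t_{c+1},\alpha+G^{(r)})\le\dbH(\alpha+G(a',c)\mid t_{c+1},\alpha+G_r).$$
Denote the right hand side by $H_r$, so that $H_r\le k-r$. Conditioning on $t_{c+1}$ in place of $t_c$ increases $h(a,c)$ by $\dbI(t_{c+1};\alpha+G(a,c)\mid t_c)\le z_c$. Thus (\ref{3.2}) gives
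\begin{equation}\label{4.10}
h(a,c)-h(a,c+1)\ge\sum_{r=1}^{k-1}(k-r-H_r)-z_c.
\end{equation}

Starting from $(0,0)$, for each $c<n$ in turn we increase the first coordinate to $a(c)$, using (\ref{4.9}) or (\ref{4.3}), and then increase the second by $1$, using (\ref{4.10}). Terms with $a'\ge N$ are bounded below by $0$. The choice $a(c)=c+1$ gives (\ref{4.7}), by (\ref{4.2}) and (\ref{4.4}). In general, the bounds (\ref{4.4}) and (\ref{4.5}) show that
$$k-r-H_r\ge(k-r)\gamma_{a'}-O(\Delta(a',c)+1/\log p).$$
Since $a'-c\le k$, we obtain (\ref{4.8}) from (\ref{4.2}).
\end{proof}

It remains to choose a depth at which to stop. Given $\Lambda\ge0$, we take
\begin{equation}\label{4.11}
N=\min\{\lceil K\Lambda\rceil+1,\lfloor\lg X\rfloor\},
\end{equation}
and let $\grE$ be the set of $\alpha$ with $\sum_t|f_N(\alpha;t)|^2>pX$. This set is empty when $p^{N+1}>X$. Distinct integers $x$ and $y$ are determined by $x-y$ and $x^2-y^2$, so the sum has mean $X$ and variance at most $X^2p^{-N}$. In all cases, therefore,
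\begin{equation}\label{4.12}
\mes\grE\le p^{-K\Lambda-1}.
\end{equation}
If $\alpha\notin\grE$ almost surely, then (\ref{3.4}), applied to $t$ given $\alpha$, shows that $\Lambda_N\le\zeta_N+1$. Hence by (\ref{4.1}),
\begin{equation}\label{4.13}
\sum_{a<N}\psi_a\ge\Lambda_0-1-O(\lg(1/\dbP(\calA))).
\end{equation}

\begin{lemma}\label{lemma4.3}
When $0<s<K$, one has $\int|f(\alpha;X)|^{2s}\d\alpha\ll X^s$.
\end{lemma}

\begin{proof}
We may suppose that $\vartheta=(K-k+1)/s$ is less than $1$. Let $B\ge1$ be the least constant admissible for all $X\le X_0$, and fix a prime $p$ large in terms of $s$ and $k$. Suppose that $p\le\lambda^2=p^\Lambda\le X\le X_0$. Let $E$ be the set of $\alpha\notin\grE$ with $|f(\alpha;X)|\ge\lambda X^{1/2}$. If $E$ has positive measure, take $\alpha$ uniform on $E$, with no further conditioning. By (\ref{4.7}), (\ref{4.1}) and (\ref{4.13}),
\begin{align*}
h_0-h_N&\ge(k-1)\sum_{a<N}\psi_a+(K-k+1)(\Lambda_0-\Lambda_N)-O(1+\Lambda/\log p)\\
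&\ge K\Lambda-\vartheta s\Lambda_N-O(1+\Lambda/\log p).
\end{align*}
Now $|f_N|$ is the modulus of a Weyl sum of length at most $2X/p^N$ at the point $A_{p^N,t}\alpha$. Thus (\ref{3.3}) gives $s\Lambda_N\le h_N+\lg(2^sB)$. Since $h_N\ge0$ and $\mes E=p^{-h_0}$, we deduce that
$$\mes(E\cup\grE)\le p^{O(1)}B^\vartheta\lambda^{-2K+O(1/\log p)}.$$
Integration over $\lambda$ yields $B\ll B^\vartheta$. Hence $B\ll1$, uniformly in $X_0$.
\end{proof}

\section{The spacing of large values}
We now examine the circumstances in which the last argument is close to being sharp. In the next lemma, entropies are taken to the base $Q$.

\begin{lemma}\label{lemma5.1}
Let $m\ge0$. Suppose that $\Lambda$ is large in terms of $k$ and $m$, and that $Q$ is large in terms of $k$, $m$ and an upper bound for $\Lambda$. Let $U$ be a product of $m$ primes from $[Q,2Q]$, not necessarily distinct. Then every random point $\alpha$ with $|f(\alpha;X)|^2\ge XQ^\Lambda$ satisfies
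$$\dbH(\alpha\mid U\alpha)\ll\omega,\quad\text{where}\quad\omega=\dbD(\alpha)-K\Lambda+1/\Lambda .$$
The implicit constant does not depend on $\Lambda$.
\end{lemma}

\begin{proof}
We write $o(1)$ for quantities tending to $0$ as $Q\to\infty$ with $\Lambda$ bounded. Lemma \ref{lemma4.3} and (\ref{3.3}) show that $\omega\ge1/\Lambda-o(1)$, and this settles the case $m=0$. We proceed by induction. Let $p$ be a prime factor of $U$. Changing the base from $Q$ to $p$ alters bounded quantities by $o(1)$, and we adopt the notation of \S4, with $N$ given by (\ref{4.11}).

Partition the probability space of $(\alpha,t)$ according to which of the conditions
$$\alpha\in\grE,\qquad\pi_0<1/(p\log p),\qquad u_a\ge p^\eta\quad(0\le a<N)$$
are satisfied. There are boundedly many parts. Conditioning on the partition therefore changes $\dbH(\alpha\mid U\alpha)$ and $\dbD(\alpha)$ by $o(1)$, and parts of probability at most $1/\log p$ contribute $o(1)$ to the former. It thus suffices to prove the conclusion after conditioning on a part $\calA$ of larger probability. On such a part $\pi_0\ge1/(p\log p)$. Since $\dbH(\alpha\mid U\alpha)\le2km$, we may suppose that $\omega\le\frac12$, and then (\ref{4.12}) shows that $\alpha\notin\grE$ on $\calA$.

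By Lemma \ref{lemma4.3} and (\ref{3.3}), we have $h_n\ge K\Lambda_n-o(1)$. Hence (\ref{4.1}) gives
\begin{equation}\label{5.1}
h_0-h_n\le K\sum_{a<n}\psi_a-K\zeta_n+\omega\quad(1\le n\le N).
\end{equation}

Our first objective is to find $k$ consecutive indices at which $\psi_a$ is close to $1$. A comparison of (\ref{5.1}) and (\ref{4.7}) with $n=N$ shows that $\zeta_N\ll1$. Next apply (\ref{4.8}) with $n=N$, choosing $a(c)$ to maximise $g_{a(c)}$ for each $c<N-1$. Since $\sum_{a=1}^Ng_a=(K-k)\sum_a\gamma_a-O(1)$, a second comparison with (\ref{5.1}) yields
$$\sum_{a<N}(\gamma_a-\psi_a)+\sum_{a=1}^{N-1}\max\{g_{a+1}-g_a,0\}\ll1.$$
All the terms here are non-negative. The sequence $(g_a)$ is bounded, and so $\sum_a|g_{a+1}-g_a|\ll1$. But when $b$ is active, one has
$$g_b-g_{b+1}=\sum_{i=1}^{k-1}(1-\gamma_{b+i}).$$
At inactive indices $\psi_a\le\eta$, and $\eta N\le\Lambda/4+1$. So (\ref{4.13}) shows that at least $\Lambda/2$ indices in $[1,N-k]$ are active. On averaging over them, we find an index $b$ in this interval with
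\begin{equation}\label{5.2}
\sum_{i=0}^{k-1}(1-\psi_{b+i}+z_{b+i})\ll1/\Lambda .
\end{equation}

The proof of Lemma \ref{lemma4.2} is valid for any joint distribution of $\alpha$ and $t$, and we now apply it with $b+k$ and $t_{b+k}$ in place of $N$ and $t$. By (\ref{5.2}) and the bound $\psi_a\le1$,
\begin{equation}\label{5.3}
\sum_{r=0}^{k-1}(k-r)\sum_{c<b}\psi_{c+r}\ge K\sum_{a<b}\psi_a+(1-\psi_0)-O(1/\Lambda).
\end{equation}
Thus (\ref{4.7}) and (\ref{5.1}), with $n=b$, imply that $1-\psi_0+\zeta_{b+k}\ll\omega$. Next take $n=b$ and $a(c)=\min\{c+2,b\}$ in (\ref{4.8}). The main terms there exceed the left hand side of (\ref{5.3}) by at least $g_b-g_1$, and so (\ref{5.1}) and (\ref{5.2}) give
$$g_1\ge g_b-O(\omega)\ge K-k-O(\omega).$$
The case $n=1$ of (\ref{4.8}) now shows that $h_0-h_1\ge K-O(\omega)$.

Put $\alpha'=A_{p,t_1}\alpha$. We have just seen that
$$\dbI(\alpha;t_1)\le z_0\ll\omega,\qquad\dbH(\alpha\mid\alpha',t_1)\le K-h_0+h_1\ll\omega,$$
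and that $\dbD(\alpha')\le h_1\le K(\Lambda-1)+O(\omega)$. Also $|f_1|^2\ge\pi_0|f_0|^2/p$, so that with $X'=\lfloor X/p\rfloor$ one has $|f(\alpha';X')|^2\ge X'Q^{\Lambda-1-1/\Lambda}$. The inductive hypothesis therefore gives $\dbH(\alpha'\mid(U/p)\alpha')\ll\omega$. Since $(U/p)\alpha'$ is determined by $U\alpha$ and $t_1$, we conclude that
$$\dbH(\alpha\mid U\alpha)\le\dbI(\alpha;t_1)+\dbH(\alpha'\mid(U/p)\alpha')+\dbH(\alpha\mid\alpha',t_1)\ll\omega .\qedhere$$
\end{proof}

We call a point $\alpha$ of a set $E\subseteq\dbT^k$ \emph{$U$-crowded} when $\alpha+\Gamma(U)$ contains more than $Q^{1/10}$ points of $E$.

\begin{lemma}\label{lemma5.2}
There are numbers $\Lambda^*\ge10$ and $\delta_0>0$, depending only on $k$, with the following property. Suppose that $Q$ is large, that $Q^{\Lambda^*}\le\lambda^2\le Q^{\Lambda^*+2}$, and that $U$ is a product of $2k$ primes from $[Q,2Q]$. Then the $U$-crowded points of $\{\alpha:|f(\alpha;X)|>\lambda X^{1/2}\}$ have measure at most $\lambda^{-2K}Q^{-\delta_0}$.
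\end{lemma}

\begin{proof}
Suppose that their measure is $\lambda^{-2K}Q^{-y}$. A point uniformly distributed among them has $\dbH(\alpha\mid U\alpha)\ge1/10$. Lemma \ref{lemma5.1} gives $y+1/\Lambda^*\gg1$, and we have only to take $\Lambda^*$ large enough.
\end{proof}

\section{The passage to shorter sums}
When $0<\mu\le1$, write
$$F_X(\alpha)=\frac{|f(\alpha;X)|}{\mu X},\qquad\Psi_X=\max\{F_X^2-1,0\},\qquad M(X)=(\mu^2X)^K\int\Psi_X .$$
We put $\lambda=\mu X^{1/2}$, and from now on define $Q$ by the relation $\lambda^2=Q^{\Lambda^*+2}$.

\begin{lemma}\label{lemma6.1}
Suppose that $\lambda$ is large. Let $q\in[Q,2Q]$ be prime, let $Y$ be an integer with $0\le X-qY\le2XQ^{-1/2}$, and put $E=\{\alpha:F_{qY}(\alpha)>1\}$. Then there are sets $E_t\subseteq E$ $(0\le t<q)$ such that $A_{q,t}$ is injective on $E_t$, and
\begin{equation}\label{6.1}
M(X)\le\frac{(\mu^2Y)^K}{q}\sum_{t=0}^{q-1}\int_{A_{q,t}E_t}\Psi_Y+O(\lambda^{-\delta}).
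\end{equation}
Here $\delta>0$ depends only on $k$. In particular, $M(X)\le M(Y)+O(\lambda^{-\delta})$.
\end{lemma}

\begin{proof}
We use Lemma \ref{lemma4.3} with $s$ close to $K$. It gives
$$\|F_X\|_{2s}+\|F_{qY}\|_{2s}\ll\lambda^{-1}\quad\text{and}\quad\|F_X-F_{qY}\|_{2s}\ll\lambda^{-1}Q^{-1/4}.$$
Since $|\Psi_X-\Psi_{qY}|\le2|F_X-F_{qY}|\max\{F_X,F_{qY}\}^{2s-1}$, H\"older's inequality shows that $M(X)=M(qY)+O(\lambda^\eps Q^{-1/4})$. Let $\Phi$ equal $F_Y^2$ where $F_Y>\frac12$, and $0$ elsewhere. The same lemma gives
\begin{equation}\label{6.2}
\mes E+\int\Psi_{qY}^2+q^{-K}\int(\Phi+\Phi^2)\ll\lambda^{\eps-2K}.
\end{equation}
By Lemma \ref{lemma5.2} and Schwarz's inequality, the $q^{2k}$-crowded points of $E$ contribute $O(\lambda^\eps Q^{-\delta_0/2})$ to $M(qY)$. Let $E'$ be the remainder of $E$, and let $E^*\subseteq E'$ be a measurable set containing one point from each coset of $\Gamma(q)$ that meets $E'$.

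Fix $\alpha\in E^*$, and let $\alpha+R_i/q$ $(1\le i\le n)$ be the points of $E'$ in its coset, so that $n\le Q^{1/10}$. By Weil's bound, the functions $e(R_i(t)/q)$ on $\dbF_q$ have normalised inner products at most $kq^{-1/2}$ in modulus. It therefore follows from (\ref{3.1}) that
$$\sum_{i=1}^nF_{qY}(\alpha+R_i/q)^2\le\frac{1+kQ^{-2/5}}{q}\sum_tF_Y(A_{q,t}\alpha)^2.$$
Consequently
$$\int_{E'}\Psi_{qY}\le\frac1q\sum_t\int_{E^*}(\Psi_Y+kQ^{-2/5}\Phi)(A_{q,t}\alpha)\d\alpha .$$
The map $A_{q,t}$ has Jacobian $q^K$, and its fibres contain at most $Q^{1/10}$ points of $E^*$. So the term involving $\Phi$ contributes $O(\lambda^{\eps-2K}Q^{-3/10})$.

Let $E_t$ consist of the points of $E^*$ that share their image under $A_{q,t}$ with no other point of $E^*$. By Lemma \ref{lemma3.1}, a point of $E^*$ lies outside $E_t$ for at most $kQ^{1/10}$ values of $t$. Schwarz's inequality and (\ref{6.2}) then show that
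$$\frac1q\sum_t\int_{E^*\setminus E_t}\Psi_Y(A_{q,t}\alpha)\d\alpha\ll\lambda^{\eps-2K}Q^{-2/5}.$$
A change of variables on each $E_t$ completes the proof.
\end{proof}

\begin{lemma}\label{lemma6.2}
One has $M(X)\ll1$, uniformly in $\mu$ and $X$. Consequently
\begin{equation}\label{6.3}
\mes\{\alpha:|f(\alpha;X)|>yX^{1/2}\}\ll y^{-2K}\quad(y>0).
\end{equation}
\end{lemma}

\begin{proof}
Keep $\mu$ fixed, and apply Lemma \ref{lemma6.1} repeatedly with $Y=\lfloor X/q\rfloor$. Each step multiplies $\log\lambda$ by a factor close to $1-1/(\Lambda^*+2)$, so the errors have bounded sum. Once $\lambda$ is bounded, Parseval's identity gives $M(X)\le\lambda^{2K-2}\ll1$. The bound (\ref{6.3}) follows because $\Psi_X\ge3$ where $F_X\ge2$.
\end{proof}

Thus far we have used nothing that distinguishes the higher degrees from the quadratic case. The remaining sections show that $M(X)$ is in fact small.

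\section{The amalgamation process}
The argument of this section is purely combinatorial. Let $\calX_1,\ldots,\calX_L$ be finite sets, each equipped with a family of subsets called \emph{lines}. We suppose that every line has at most $2Q$ points, and that two distinct lines have fewer than $k$ points in common. Put $\calX=\calX_1\times\ldots\times\calX_L$.

An \emph{$n$-slice} of $\calX$ is obtained by fixing all but $n$ coordinates. An \emph{$\ell$-cube} is obtained by fixing all but $\ell$ coordinates, and letting each of these run independently over a line. A $1$-cube in the $i$th coordinate is called an \emph{$i$-line}, and two $i$-lines are \emph{parallel} when they come from the same line of $\calX_i$.

\begin{lemma}\label{lemma7.1}
Let $\kappa>0$ be sufficiently small in terms of $k$, and suppose that
\begin{equation}\label{7.1}
1\le\ell\le\kappa^{-1},\qquad L\ge\kappa^{-4},\qquad\kappa^{10\ell}\ge Q^{-1/10}.
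\end{equation}
Let $S\subseteq\calX$ have at most $2Q^{11/10}$ points in each $1$-slice, and at most $4Q^{21/10}$ in each $2$-slice. Suppose that, for at least $\kappa L|S|$ pairs $(x,i)$, the point $x\in S$ lies on an $i$-line containing at least $\kappa Q$ points of $S$. Then at least $\kappa|S|/16$ points of $S$ lie in $\ell$-cubes containing at least $(2\kappa^4Q)^\ell$ points of $S$.
\end{lemma}

\begin{proof}
Write $n(\calL)=|\calL\cap S|$, and call an $i$-line $\calL$ \emph{rich} when $n(\calL)\ge Q^{9/10}$. By Lemma \ref{lemma3.2}, the sum of $n(\calL)$ over the rich lines in a $1$-slice is at most twice the number of points of $S$ in that slice. Thus there are $O(Q^{1/5})$ rich $i$-lines in a $1$-slice, $O(Q^{6/5})$ in a $2$-slice, and $O(|S|Q^{-9/10})$ altogether. It follows that only $O(|S|Q^{-7/10})$ points lie on two rich $i$-lines.

Say that $x\in S$ is \emph{attached} to an $i$-line $\calL$ when $n(\calL)\ge\kappa Q$ and $\calL$ is the only rich $i$-line through $x$. There are at least $\frac12\kappa L|S|$ attachments, involving at most $2L|S|/(\kappa Q)$ lines. We repeatedly delete all attachments of any point having fewer than $\kappa L/8$, and of any line having fewer than $\kappa^2Q/16$. At least $\frac14\kappa L|S|$ attachments survive, and we refer henceforth only to these. The set $S$ and the numbers $n(\calL)$ are left unchanged.

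We next show that a rich line seldom loses many points on being moved in a second direction. Let $i\ne j$, and let $x$ and $x'$ be attached to the same $j$-line. Call $(x,x')$ \emph{$(i,j)$-bad} when there is a rich $i$-line $\calL$ through $x$ whose parallel $\calL'$ through $x'$ has $n(\calL')<\kappa^{10}n(\calL)$. We claim that the number of $(i,j)$-bad pairs is $O(\kappa^{10}Q|S|)$.

Given a rich $i$-line $\calL$, sort those of its points which are attached to $j$-lines according to the parallel classes of these lines. Let $n'(\calL)$ be the number of such points outside a largest class. Then at least $n'(\calL)^2$ ordered pairs of points of $\calL$ are attached to non-parallel $j$-lines. Two non-parallel $j$-lines in a $2$-slice supply fewer than $k$ pairs of points with equal $j$th coordinates, and each such pair lies on $O(Q^{1/5})$ rich $i$-lines. Hence
$$\sum_\calL n'(\calL)^2\ll|S|Q^{-9/10}\cdot Q^{6/5}\cdot Q^{1/5}=|S|Q^{1/2},$$
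and Cauchy's inequality gives $\sum_\calL n'(\calL)\ll|S|Q^{-1/5}$. For $x$ in the largest class, there are at most $2Q$ possibilities in all for $\calL'$, and each is responsible for at most $\kappa^{10}n(\calL)$ bad pairs. The total number of bad pairs is therefore at most
$$2Q\sum_\calL\bigl(\kappa^{10}n(\calL)+n'(\calL)\bigr)\ll\kappa^{10}Q|S|,$$
as claimed.

Now let $x_0$ be the point of a uniformly chosen attachment. Given $x_{m-1}$, choose uniformly a line to which it is attached, say an $i_m$-line, and then choose $x_m$ uniformly among the points attached to this line. This walk is stationary, so that $\dbP(x_m=x)\le4/(\kappa|S|)$. Given the past, each direction is chosen with probability at most $8/(\kappa L)$, and then each point with probability at most $16/(\kappa^2Q)$. We call the walk $x_0,\ldots,x_\ell$ \emph{successful} when
\begin{itemize}
\item[(a)] the directions $i_1,\ldots,i_\ell$ are distinct;
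\item[(b)] for no $m<n$ is $(x_m,x_{m-1})$ an $(i_n,i_m)$-bad pair;
\item[(c)] for no $n$ does $x_0$ lie on two rich $i_n$-lines.
\end{itemize}
These conditions fail with probabilities $O(\ell^2/(\kappa L))$, $O(\ell^2\kappa^5)$ and $O(\ell\kappa^{-2}Q^{-7/10})$, respectively. By (\ref{7.1}), the walk is successful with probability at least $\frac12$.

In a successful walk, move the line used at the $n$th step parallel to itself through $x_{n-1},x_{n-2},\ldots,x_0$. By (b) and induction, it always contains at least $\kappa^{10\ell}Q\ge Q^{9/10}$ points of $S$. It therefore arrives at the unique rich $i_n$-line through $x_0$. So $x_\ell$ lies in the cube spanned by the rich lines through $x_0$ in the directions $i_1,\ldots,i_\ell$, and this cube depends only on $x_0$ and the directions.

There are at least $\kappa|S|/16$ starting points from which the probability of success is at least $\frac14$. For each of these, some sequence of directions is shared by at least $\frac14(\kappa^3Q/128)^\ell\ge(2\kappa^4Q)^\ell$ successful walks. Their endpoints are distinct, by (a), and the lemma follows.
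\end{proof}

\section{An estimate for very long sums}
It is here that the hypothesis $k\ge3$ plays its part. We require two known results. First, let $n\ge2$, and let $\tau$ and $\delta$ be positive numbers with $\tau^{-1}>4n(n-1)$ and $\delta>n\tau$. Then for large $X$, the bound $|f_n(\alpha;X)|\ge X^{1-\tau}$ implies that there are integers $q,a_1,\ldots,a_n$ with
\begin{equation}\label{8.1}
1\le q\le X^\delta\quad\text{and}\quad|q\alpha_j-a_j|\le X^{\delta-j}\quad(1\le j\le n)
\end{equation}
(see \cite[Theorem 1.6]{Woo2012}). Secondly, the integral $\grJ_n(\sigma)$ converges for $\sigma>\frac12n(n+1)+1$, and when $n\ge3$ the series $\grS_n(\sigma)$ converges for $\sigma>\frac12n(n+1)+2$ (see \cite[Theorems 1.3 and 2.4]{ACK}, the latter being due to Hua). The usual bound for Gauss sums shows that $\grS_2(\sigma)$ converges for $\sigma>6$.

\begin{lemma}\label{lemma8.1}
There is a number $A$, depending only on $k$, with the following property. Let $W$ and $Z$ be natural numbers with $W$ even, put $Y=Z/W$, and suppose that $Y^A\le W\le Y^{A+2}$. Then the set of $\alpha\in\dbT^k$ for which
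\begin{equation}\label{8.2}
\sum_{t=0}^{W-1}\Bigl|\sum_{\substack{0\le x<Z\\x\equiv t\ ({\rm mod}\ W)}}e(\alpha(x))\Bigr|^2\ge7Z
\end{equation}
has measure $O(W^{k-K}Y^{-1/4})$.
\end{lemma}

\begin{proof}
We may suppose that $Y$ is large. Put $(\beta_1,\beta)=W\alpha$, with $\beta=(\beta_2,\ldots,\beta_k)$. This substitution preserves measure. Write
$$P_h(x;\beta)=W^{-1}\sum_{j=2}^k\beta_j\bigl((x+Wh)^j-x^j\bigr).$$
On expanding (\ref{8.2}), we obtain
\begin{equation}\label{8.3}
\Bigl|\sum_{1\le h<Y}e(\beta_1h)Z^{-1}\sum_{0\le x<Z-Wh}e(P_h(x;\beta))\Bigr|\ge3.
\end{equation}
The coefficients of $x,\ldots,x^{k-1}$ in $P_h$ form the vector $hB_h\beta$, where $B_h$ is the triangular matrix with entries $\binom ji(Wh)^{j-i-1}$ $(1\le i<j\le k)$. Its determinant is $k!$.

One of the inner sums in (\ref{8.3}) has modulus, and hence length, at least $Z/Y$. If $A$ is large, then (\ref{8.1}) shows that $hB_h\beta$ has a rational approximation with denominator at most $Z^{1/10}$ and $i$th error at most $Z^{1/8-i}$. On inverting $hB_h$, and noting that $Wh\le Z$, we find that $\beta$ lies in the set $\grN$ of points
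$$\beta=b/r+\xi,\qquad r\le Z^{1/6},\quad(r,b_2,\ldots,b_k)=1,\quad|\xi_j|\le Z^{7/6-j}.$$
The boxes comprising $\grN$ are disjoint. On $\grN$ we put $v_h(\beta)=S_h(b/r)I_h(\xi)$, where
$$S_h(b/r)=r^{-1}\sum_{x=1}^re(P_h(x;b/r)),\qquad I_h(\xi)=Z^{-1}\int_0^{Z-Wh}e(P_h(x;\xi))\d x.$$
Division into residue classes modulo $r$ shows that the $h$th term of (\ref{8.3}) is $e(\beta_1h)v_h(\beta)+O(YZ^{-2/3})$.

Suppose that $h$ and $d=(h,r)$ are given. The point $hB_hb/r$ of $\dbT^{k-1}$ determines $hb/r$ up to $k!$ choices. The latter point has order $r/d$, so it determines $r$, and determines $b$ up to $d^{k-1}$ choices. Hence, for $\sigma\ge K-k$, a change of variables gives
\begin{equation}\label{8.4}
\int_{\substack{\beta\in\grN\\(h,r)=d}}|v_h(\beta)|^\sigma\d\beta\ll(d/h)^{k-1}Z^{k-K}\grS_{k-1}(\sigma)\grJ_{k-1}(\sigma).
\end{equation}
We take $\sigma=K-k+2+\eps$ when $k\ge4$, and $\sigma=6+\eps$ when $k=3$.

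The terms with $|v_h|<1/Y$ contribute at most $1$ to (\ref{8.3}). We divide the others into $O((\log Y)^3)$ classes
$$\calH(\beta)=\{h:H\le h<2H,\ D\le(h,r)<2D,\ \varrho\le|v_h(\beta)|<2\varrho\}.$$
It suffices to estimate, for fixed $H$, $D$ and $\varrho$, the measure $\Omega$ of the set on which
$$T(\beta_1,\beta)=\sum_{h\in\calH(\beta)}e(\beta_1h)v_h(\beta)$$
satisfies $|T|\ge(\log Y)^{-4}$. The divisor bound gives $|\calH(\beta)|\ll Y^\eps H/D$, so we may suppose that $\varrho^{-1}\ll Y^\eps H/D$. By (\ref{8.4}),
\begin{equation}\label{8.5}
\int_\grN|\calH(\beta)|\d\beta\ll Y^\eps\varrho^{-\sigma}H(D/H)^{k-1}Z^{k-K}.
\end{equation}
Parseval's identity in $\beta_1$ therefore yields
\begin{equation}\label{8.6}
\Omega\ll Y^\eps H(H/D)^{\sigma-k-1}Z^{k-K}.
\end{equation}
When $k\ge4$ this is $O(Y^{K-2k+2+\eps}Z^{k-K})=O(W^{k-K}Y^{-1})$, which is more than we need.

When $k=3$ we obtain only $\Omega\ll Y^{3+\eps}D^{-2}Z^{-3}$, and must extract further cancellation from the sum over $h$. Write $W=2w$, and let $r_1$ be the reduced denominator of $b_3w^2/r$.

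Consider first the $\beta$ with $r_1\le Y$. A quadratic Gauss sum with coefficients $a_1/q$ and $a_2/q$, where $(q,a_1,a_2)=1$, vanishes unless $(q,a_2)=1$. Here $a_2/q=3hb_3/r$, so that $q$ divides $r_1w^2$. Only $O(Y^{1+\eps})$ values of $q$ occur, and each contributes $O(1)$ to $\grS_2(4+\eps)$. For these $\beta$ we may therefore use (\ref{8.6}) with $\sigma=4+\eps$ and an additional factor $Y^{1+\eps}$. Their contribution to $\Omega$ is $O(Y^{2+\eps}Z^{-3})$.

Suppose then that $r_1>Y$. With $z=x+wh$, one has
$$P_h(x;\beta)=h(3\beta_3z^2+2\beta_2z)+\beta_3w^2h^3.$$
When $u$ is a unit modulo $r$, the substitution $(b_2,b_3)\mapsto(ub_2,u^2b_3)$, with $\xi$ fixed, thus multiplies $v_h$ by $e((u^2-1)b_3w^2h^3/r)$. It preserves $r_1$ and $\calH(\beta)$. If $h_1+h_2=h_3+h_4$, then
$$n=h_1^3+h_2^3-h_3^3-h_4^3=3(h_1+h_2)(h_1-h_3)(h_1-h_4).$$
By the standard bound for Gauss sums over reduced residues, the mean of $e(u^2b_3w^2n/r)$ over $u$ is $O(Y^\eps(r_1,n)^{1/2}r_1^{-1/2})$. There are $O(H^2)$ quadruples with $n=0$, and for the others we sum over the three factors of $n$ separately. In this way we see that the mean over $u$ of $\int_0^1|T|^4\d\beta_1$ is
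$$\ll Y^\eps\varrho^4(H^2+H^3Y^{-1/2}).$$
Only those $\beta$ with $|\calH(\beta)|\gg Y^{-\eps}\varrho^{-1}$ contribute to $\Omega$, and by (\ref{8.5}) these have measure $O(Y^\eps\varrho^{-5}D^2H^{-1}Z^{-3})$. The contribution in question is therefore $O(DY^{5/2+\eps}Z^{-3})$. Since $\min\{Y^3D^{-2},DY^{5/2}\}\le Y^{8/3}$, we conclude that $\Omega\ll W^{-3}Y^{\eps-1/3}$.
\end{proof}

\section{The critical mean value}
We return to the notation of \S6, and carry out the plan described in \S2.

\begin{lemma}\label{lemma9.1}
There is a number $C_0$, depending only on $k$, with the following property. Suppose that $T=\log(1/\mu)$ is large, and that $\log\lambda\ge V$, where $V=C_0(T\log T)^{1/2}$. Then $M(X)\ll T^{-2}$.
\end{lemma}

\begin{proof}
By repeated application of Lemma \ref{lemma6.1}, with total error $O(e^{-\delta V})$, we may suppose that $V\le\log\lambda\le2V$. Then $\log Q\asymp V$. We assume that $M(X)\ge T^{-2}$, and derive a contradiction.

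Put $\kappa=T^{-5}$ and $L=\lceil\kappa^{-4}\rceil$. By Chebyshev's estimates, some subinterval of $[Q,2Q]$ of length $Q^{1/2}$ contains a set $\calP$ of $L$ primes. Lemma \ref{lemma6.1} applies to every $q\in\calP$ with the same integer $Y=\lfloor X/\max\calP\rfloor$, and $\log Y\asymp T$. With $A$ as in Lemma \ref{lemma8.1}, put $\ell=\lceil A\log Y/\log Q\rceil$. Then $\ell\log(1/\kappa)\ll V/C_0^2$, so that (\ref{7.1}) holds when $C_0$ is large.

Write $\varsigma=(\mu^2Y)^{-K}$. Let $S$ be obtained from $\{\beta:F_Y(\beta)>1\}$ by deleting its $(qq')^k$-crowded points for all $q,q'\in\calP$. By Lemma \ref{lemma5.2}, the deleted set has measure at most $L^2Q^{-\delta_0}\varsigma$. By (\ref{6.3}), both $\mes S$ and $\int\Psi_Y^2$ are $O(\varsigma)$. Thus (\ref{6.1}) and Schwarz's inequality show that, for each $q\in\calP$,
\begin{equation}\label{9.1}
q^{-1}\sum_t\mes(S\cap A_{q,t}E_t)\gg T^{-4}\varsigma .
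\end{equation}
Call $\alpha$ \emph{$q$-dense} when $A_{q,t}\alpha\in S$ for at least $\kappa Q$ integers $t\in[0,q)$. The points of $E$ that are not $q$-dense contribute at most $\kappa q^K\mes E\ll\kappa\varsigma$ to (\ref{9.1}). So if $S_{q,t}$ denotes the set of points $A_{q,t}\alpha\in S$ with $\alpha$ being $q$-dense, then
\begin{equation}\label{9.2}
q^{-1}\sum_t\mes S_{q,t}\ge2\kappa\max\{\varsigma,\mes S\}.
\end{equation}

We now construct the space to which Lemma \ref{lemma7.1} applies. For $q\in\calP$, let $\calX_q$ consist of the pairs $(t,\gamma+\ker A_{q,t})$, with $t\in\dbZ/q\dbZ$ and $\gamma\in\Gamma(q^k)$. A line is obtained by fixing $\gamma$ and varying $t$. By Lemma \ref{lemma3.1}, distinct lines have fewer than $k$ common points. Let $U$ be the product of the primes in $\calP$. The Chinese Remainder Theorem identifies $\calX=\prod_q\calX_q$ with the set of pairs $(x,\gamma+\ker A_{U,x})$, where $0\le x<U$ and $\gamma\in\Gamma(U^k)$.

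For $P\in\dbT^k$, let $S_P\subseteq\calX$ be defined by the condition $A_{U,x}(P+\gamma)\in S$. The points having a given value of $x$, in a slice in the directions $q$ and $q'$, map injectively into a coset of $\Gamma((qq')^k)$. Hence $S_P$ satisfies the hypotheses on slices in Lemma \ref{lemma7.1}.

Write $x=x_0+(U/q)t$ with $0\le x_0<U/q$, and suppose that $A_{U,x}(P+\gamma)=A_{q,t}\alpha$. Then $\alpha-A_{U/q,x_0}(P+\gamma)$ lies in $\ker A_{q,t}$. Since $A_{U/q,x_0}$ is an automorphism of $\Gamma(q^k)$, we may alter $\gamma$, without changing the point of $\calX$, so that $\alpha=A_{U/q,x_0}(P+\gamma)$. On varying $t$ we obtain a $q$-line through this point, whose images are the polynomials $A_{q,t'}\alpha$ $(0\le t'<q)$. Thus every point with image in $S_{q,t}$ lies on a $q$-line containing at least $\kappa Q$ points of $S_P$.

Take $P$ uniformly at random, and let $I_P\le L|S_P|$ be the number of pairs counted in Lemma \ref{lemma7.1}. We have $\dbE|S_P|=|\calX|\mes S$, while (\ref{9.2}) gives
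$$\dbE I_P\ge2\kappa L|\calX|\max\{\varsigma,\mes S\}.$$
The $P$ with $I_P\ge\kappa L|S_P|$ account for at least half of $\dbE I_P$, and so contribute at least $\kappa\varsigma|\calX|$ to $\dbE|S_P|$. We apply Lemma \ref{lemma7.1} to these $P$, and select the most popular set of directions. This yields $\ell$ primes of $\calP$, with product $W$, having the following property. With probability at least $\kappa^2\varsigma L^{-\ell}/16$, a uniformly chosen point of $\calX$ lies in a cube in these directions containing at least $\kappa^{4\ell}W$ points of $S_P$.

The images of the points of such a cube are the polynomials $A_{W,t}\alpha$ $(0\le t<W)$ for some $\alpha$, where now $x=x_0+(U/W)t$. Since $\kappa^{4\ell}\mu^2Y\ge14$, this $\alpha$ belongs to the set
$$\calT=\Bigl\{\alpha:\sum_{t=0}^{W-1}|f(A_{W,t}\alpha;Y)|^2\ge14WY\Bigr\}.$$
This set is invariant under $\Gamma(W)\subseteq\ker A_{W,t}$, and so $\mes(A_{W,t}\calT)\le W^{K-k}\mes\calT$. The image of each fixed point of $\calX$ is uniformly distributed in $\dbT^k$. It follows that
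$$W^{K-k}\mes\calT\ge\kappa^2\varsigma L^{-\ell}/16\ge e^{-O(V)}.$$

On the other hand, Cauchy's inequality shows that each $\alpha\in\calT$ satisfies (\ref{8.2}) with $Z=WY$ and modulus $2W$. Since $Y^A\le W\le Y^{A+1}$, Lemma \ref{lemma8.1} gives $W^{K-k}\mes\calT\ll Y^{-1/4}$. But $V=o(\log Y)$, and we have the desired contradiction.
\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem1.1}]
Take $\mu=2^{-j}$, where $j\ge1$ and $\mu\ge X^{-1/2}$. The points with $2\mu X<|f(\alpha;X)|\le4\mu X$ contribute $O(X^KM(X))$ to $J_{K,k}(X)$. The points lying in none of these sets have $|f(\alpha;X)|\le4X^{1/2}$, and contribute $O(X^K)$.

Put $V_0=C_0(\log X\log\log X)^{1/2}$. There are $O(V_0)$ values of $j$ with $\log\lambda<V_0$, and for these $M(X)\ll1$ by Lemma \ref{lemma6.2}. For all other $j$, Lemmata \ref{lemma6.2} and \ref{lemma9.1} give $M(X)\ll j^{-2}$. On summing over $j$, we obtain $J_{K,k}(X)\ll V_0X^K$.
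\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem1.2}]
Let $C\ge2C_0$. Let $\grM$ be the set of $\alpha\in[0,1)^k$ admitting an approximation (\ref{8.1}) with $n=k$ and $\delta=1/(4k)$. Outside $\grM$ one has $|f_k(\alpha;X)|<X^{1-\tau}$, where $\tau=1/(5k^2)$. The dissection just used therefore gives
$$\int_{\grL\setminus\grM}|f_k(\alpha;X)|^{2K}\d\alpha\ll X^K\sum_{j\ge\tau\log X}j^{-2}\ll X^K/\log X.$$
We have $\mes\grM\ll X^{(k+1)\delta-K}$, and so the integral over $\grM\setminus\grL$ is $O(X)$. On $\grM$, the sum $f_k(\alpha;X)$ differs by $O(X^\delta)$ from the usual product of a complete sum and an oscillatory integral (see \cite[Theorem 7.2]{Vau}). This error contributes $O(X^{K-1+(k+2)\delta})=o(X^K)$ to the moment. Finally, both $\grS_k(2K)$ and $\grJ_k(2K)$ converge, since $2K>K+2$. Hence
$$\int_\grM|f_k(\alpha;X)|^{2K}\d\alpha\sim\grS_k(2K)\grJ_k(2K)X^K,$$
and the theorem follows.
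\end{proof}

\end{document}
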